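\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The final configuration of the planar Schelling model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Schelling model on $\Z^2$, the nodes start with independent fair opinions and repeatedly adopt the majority opinion within distance $w$. We prove that, with probability tending to one as $w\to\infty$, the final configuration is constant on any given ball of radius $O(w)$. The region of a typical node is therefore much wider than a neighborhood, in contrast to the one-dimensional case. We deduce this from the long-time behavior of the continuum Schelling model of Holden and Sheffield, which we show is well posed on the whole plane, clusters, and almost surely does not fixate at any given point. The proof combines a sharp isoperimetric inequality, the div--curl lemma, and positive association. We also show that the smallest stable shape in $\Z^N$ has diameter of order $w^{N+1}$ for every $N\ge2$.
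\end{abstract}

\tableofcontents

\section{Introduction}

In Schelling's model \cite{Sch}, individuals of two types react to the composition of their neighborhoods, and homogeneous regions emerge from a mixed initial state. The basic question is how large these regions become in comparison with the radius $w$ of a neighborhood. We study this question in the plane, for individuals who want to belong to the local majority. Sections \ref{s:history} and \ref{s:overview} describe earlier work and the method. The model and the results are stated in Sections \ref{s:model} and \ref{s:results}.

\subsection{History}\label{s:history}

In one dimension, Brandt, Immorlica, Kamath, and Kleinberg \cite{BIKK} proved that the final regions have size polynomial in $w$. Holden and Sheffield \cite{HS} showed, for single-site updates, that the size is of order $w$ and that the final configuration has a nontrivial scaling limit.

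In two dimensions, large final regions have been obtained when the fraction of like neighbors that an individual demands differs from $1/2$. See Immorlica, Kleinberg, Lucier, and Zadimoghaddam \cite{IKLZ}, Barmpalias, Elwes, and Lewis-Pye \cite{BEL}, and Omidvar and Franceschetti \cite{OF}. Below the threshold $1/2$, a monochromatic region of diameter $O(w)$ can protect itself forever. At $1/2$ it cannot, and the arguments built on such regions do not apply.

At threshold $1/2$, Holden and Sheffield showed that the early phase of the dynamics on a torus converges to an integro-differential equation with Gaussian initial data, the \emph{continuum Schelling model}. They left several problems about $\Z^2$ open \cite[Sections 2 and 4]{HS}. Their simulations suggest that the final clusters grow superlinearly in $w$. They expected the continuum model to be well posed on the plane, and its opinion at a fixed point to have no limit. They also asked for the diameter of the smallest stable shape in $\Z^N$, which they placed between the orders $w^2$ and $w^{N+1}$. For a recent numerical study of the frozen clusters, see \cite{BM}.

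\subsection{Overview}\label{s:overview}

Superlinear growth does not follow from the absence of small stable shapes. Stripes and checkerboards of mesh $O(w)$ can be stable, and we must show that the dynamics does not produce them. We do this in the continuum model, in the logarithmic time $T$ in which interfaces move by curvature. The aim is to prove that the mean interface energy tends to zero. Suppose that its limit is positive.

First we show that energy travels a distance $o(\sqrt T)$ by time $T$. By the ergodic theorem, it is then spread evenly at scale $\sqrt T$.

Next we show that the pattern is locally a family of parallel stripes. A change of the initial data that is too small to affect the law pushes all interfaces by a polynomially small distance. A sharp isoperimetric inequality shows that every pattern other than stripes amplifies such a push exponentially.

Finally we exclude stripes. Balance of forces gives vector fields that run along the stripes and are almost free of divergence at scale $\sqrt T$. If one configuration lies below another, their stripes are locally parallel. By the div--curl lemma, their averaged fields are parallel too. By positive association, any two macroscopic behaviors of positive probability occur below a common typical configuration. Hence the direction of the stripes is deterministic, which contradicts the symmetry of the lattice.

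To return to $\Z^2$, we use a normalized energy which is almost monotone from the early phase until the end of the evolution.

Several ingredients have precedents. The use of energy flux in infinite gradient systems follows Gallay and Slijep\v cevi\'c \cite{GS}. That typical trajectories of monotone systems avoid unstable equilibria is a principle of Hirsch \cite{Hi}. Dilations of variable radius come from Caffarelli \cite{Ca}. The logarithmic cutoff is the usual route to flatness of stable interfaces in the plane; see Cinti, Serra, and Valdinoci \cite{CSV} for nonlocal perimeters. Our uniqueness proof exploits the borderline character of two dimensions, in the spirit of Aizenman and Wehr \cite{AW}. Camia, De Santis, and Newman \cite{CDN} used positive association to limit the probability of stripes in the nearest-neighbor model.

\subsection{The Schelling model}\label{s:model}

Fix $p\in[1,\infty]$, write $\|\cdot\|$ for the $\ell^p$ norm, and let $\cN=\{x:\|x\|<1\}$. For $w\in\mathbb N$, the neighborhood of $i\in\Z^N$ is $\fN(i)=\{j\in\Z^N:\|j-i\|<w\}$. Its cardinality $n$ is odd. Except where stable shapes are concerned, $N=2$.

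Node $i$ has opinion $X(i,t)\in\{-1,1\}$ at time $t$. The initial opinions are independent and uniform. Each node has an independent Poisson clock of rate one, and when the clock rings the node adopts the sign of
\[
\bar X(i,t)=\frac1n\sum_{j\in\fN(i)}X(j,t).
\]
Almost surely every opinion is eventually constant; see \cite{TT} and \cite[Proposition 3.9]{HS}. The final configuration satisfies $X(i,\infty)=\sign\bar X(i,\infty)$ for all $i$.

A nonempty finite set $A\subset\Z^N$ is a \emph{stable shape} if every node agrees with the majority of its neighborhood when the opinion is $1$ on $A$ and $-1$ elsewhere.

\subsection{Main results}\label{s:results}

\begin{thm}\label{t:main}
Let $N=2$ and $p\in[1,\infty]$. For every $r>0$,
\[
\lim_{w\to\infty}\P\big[X(\cdot,\infty)\text{ is constant on }\{i\in\Z^2:|i|\le rw\}\big]=1.
\]
\end{thm}

Thus the final configuration on $w^{-1}\Z^2$ converges in law, and the limit gives one uniformly chosen opinion to the whole plane. This is the planar counterpart of \cite[Theorem 1.2]{HS}. Equivalently, the radius of the largest monochromatic ball centered at a given node, divided by $w$, tends to infinity in probability. Our proof gives no rate.

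To state the continuum result, let $\omega$ be the area of $\cN$, and let $K=\omega^{-1}1_{\cN}$. Let $W$ be white noise on $\R^2$, and let $B$ be the continuous version of $x\mapsto\omega^{-1/2}W(x+\cN)$. For a continuous function $b$ on $\R^2$, a \emph{solution with initial data $b$} is a continuous function $Y$ on $\R^2\times[0,\infty)$ such that
\begin{equation}\label{e:model}
Y(x,s)=b(x)+\int_0^s K*\sigma(x,s')\,ds'
\end{equation}
for some measurable $\sigma$ with $|\sigma|\le1$ and $\sigma=\sign Y$ on $\{Y\ne0\}$. Convolutions act on the space variable. Up to normalization, the case $b=B$ is the continuum Schelling model of \cite{HS} with two opinions.

\begin{thm}\label{t:cont}
Almost surely there is a unique solution $Y$ with initial data $B$. As $s\to\infty$, the field $s^{-1}Y(\cdot,s)$ converges in law, locally uniformly, to a constant function whose value is uniform on $\{-1,1\}$. For each fixed $x$, almost surely $Y(x,\cdot)$ takes both positive and negative values at arbitrarily large times.
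\end{thm}

Our last result has a short, independent proof. Its upper bound is from \cite{HS}.

\begin{thm}\label{t:shape}
For $N\ge2$ and $p\in[1,\infty]$, the least diameter of a stable shape in $\Z^N$ is of order $w^{N+1}$ as $w\to\infty$.
\end{thm}

\subsection{Notation}

We write $\lambda$ for Lebesgue measure, $|\cdot|$ for the Euclidean norm, and $D(x,r)$ for the closed Euclidean disc. Note that $D(0,2/3)\subset\cN\subset D(0,2)$. We set $\sign 0=-1$. The letters $c,C$ denote positive constants, and $a\preceq b$ means $a\le Cb$. Results of \cite{HS} are numbered as in the arXiv version.

Let $\cU$ be the unit ball of $L^\infty(\R^2)$, with the metric
\[
\dist(u,u')=\sum_{j\ge1}2^{-j}\Big|\int\zeta_j(u-u')\Big|,
\]
where $(\zeta_j)$ is dense in the unit ball of $L^1$. This metric induces the weak-$*$ topology, so $\cU$ is compact. If $u_k\to u$ in $\cU$, then $K*u_k\to K*u$ locally uniformly. If moreover $|u|=1$ a.e., then $u_k\to u$ in $L^1_{\rm loc}$. The \emph{energy density} of $u\in\cU$ is $e(u)=1-u\,(K*u)$.

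\section{The continuum Schelling model}

This section proves Theorem \ref{t:cont}. We use three standard facts.

First, by the Cameron--Martin theorem, the laws of $B$ and $B+K*\phi$ are equivalent when $\phi\in L^2$. Their total variation distance is at most $C\|\phi\|_{L^2}$, and each density has second moment at most $\exp(C\|\phi\|_{L^2}^2)$.

Second, $B$ has nonnegative covariances, so its finite-dimensional marginals are positively associated \cite{Pi}. By approximation,
\begin{equation}\label{e:fkg}
\P[B\in U_1\cap U_2]\ge\P[B\in U_1]\,\P[B\in U_2]
\end{equation}
for closed increasing subsets $U_1,U_2$ of $C(\R^2)$, with the topology of locally uniform convergence.

Third, for $u\in\cU$ the function $K*u$ is Lipschitz, and
\begin{equation}\label{e:lip}
\|\nabla K*u\|\le4/\omega\quad\text{a.e.}
\end{equation}
Indeed, for smooth $u$, rotating $\omega\nabla K*u(x)$ by a right angle gives $\int u(x+\gamma)\,d\gamma$, where $\gamma$ parametrizes $\partial\cN$. The norm is invariant under this rotation, and every linear functional of dual norm one has total variation $4$ along $\gamma$. The general case follows by mollification.

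\subsection{Existence and uniqueness on the plane}

Fix a smooth nondecreasing function $g$ with $g=-1$ on $(-\infty,-1]$ and $g=1$ on $[0,\infty)$. Put $g_k(y)=g(ky)$. Picard iteration for the bounded function $Y_k-b$ gives a unique solution $Y_k=Y_k[b]$ of
\[
\partial_sY_k=K*g_k(Y_k),\qquad Y_k(\cdot,0)=b.
\]
Apply Gronwall's inequality to the supremum of the positive part of a difference. This shows that $Y_k[b]$ is increasing in $b$, is decreasing in $k$, and dominates every solution of \eqref{e:model}.

The functions $Y_k[b]-b$ are uniformly Lipschitz on bounded time intervals, so $Y_k[b]$ converges locally uniformly to a function $Y[b]$. Taking a weak-$*$ limit of $g_k(Y_k)$, we see that $Y[b]$ solves \eqref{e:model}. It is therefore the largest solution, and $-Y[-b]$ is the smallest. The function $Y[b]-b$ is measurable and increasing in $b$, and is bounded by $s$ at time $s$.

\begin{prop}\label{p:unique}
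Almost surely $Y[B]=-Y[-B]$. For each $(x,s)$, almost surely $Y[B](x,s)\ne0$.
\end{prop}

\begin{proof}
Let $\phi(x)=((2+|x|)\log(2+|x|))^{-1}$, which belongs to $L^2(\R^2)$, and let $\varphi=K*\phi$. Let $Y$ and $Y'$ be any solutions with initial data $b$ and $b+\ep\varphi$, where $\ep>0$. Let $s_j$ be the first time at which $Y'\le Y$ somewhere in $D(0,2j)$.

Before time $s_{j+1}$ we have $\sigma'\ge\sigma$ on $D(0,2j+2)$. Hence $Y'-Y\ge\ep\varphi-2(s-s_{j+1})_+$ on $D(0,2j)$, and
\[
s_j\ge s_{j+1}+\frac\ep2\min_{D(0,2j)}\varphi\ge s_{j+1}+\frac{c\,\ep}{j\log(2+j)}.
\]
The series diverges, so every $s_j$ is infinite. Thus $Y[B]\le-Y[-B-\ep\varphi]$. Subtract $B(x)$, take expectations at $(x,s)$, and let $\ep\to0$. Convergence in total variation gives
\[
\E\big[Y[B](x,s)-B(x)\big]\le\E\big[-Y[-B](x,s)-B(x)\big].
\]
The opposite inequality holds pointwise, so the two solutions agree almost surely.

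The map $\ep\mapsto Y[B+\ep\varphi](x,s)$ is strictly increasing, so it has at most one zero. The last assertion follows from Fubini's theorem and the equivalence of the laws.
\end{proof}

From now on $Y=Y[B]$ and $\sigma=\sign Y$. Their law is stationary and ergodic under translations. It is invariant under rotation by a right angle and under a change of sign.

\subsection{Transport of energy}

For logarithmic time $\tau$, define
\[
\sigma_\tau=\sigma(\cdot,e^\tau),\qquad
u_\tau=e^{-\tau}\int_0^{e^\tau}\sigma(\cdot,s)\,ds,\qquad
d(\tau)=\E|\sigma_\tau(0)-u_\tau(0)|.
\]
Then
\begin{equation}\label{e:logtime}
\partial_\tau u_\tau=\sigma_\tau-u_\tau,\qquad e^{-\tau}Y(\cdot,e^\tau)=K*u_\tau+e^{-\tau}B.
\end{equation}
Let $E(s)=\E[e(\sigma(\cdot,s))(0)]$ be the mean energy.

\begin{lem}\label{l:energy}
The function $E$ decreases to a limit $E_\infty\ge0$. As $T\to\infty$ we have $\int_0^Td(\tau)\,d\tau=o(\sqrt T)$, and for every $\chi\in C_c^\infty(\R^2)$,
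\begin{equation}\label{e:equi}
\int\chi(x)\,e(\sigma_T)(\sqrt T\,x)\,dx\longrightarrow E_\infty\int\chi\qquad\text{in }L^1(\P).
\end{equation}
\end{lem}

\begin{proof}
We work with $Y_k=Y_k[B]$, using constants independent of $k$. Put $\sigma^k=g_k(Y_k)$ and $a=g_k'(Y_k)\ge0$, so that $\partial_s\sigma^k=a\,K*\sigma^k$. By Proposition \ref{p:unique}, $\sigma^k\to\sigma$ almost surely at each point. The mean energy $E_k$ of $\sigma^k$ therefore tends to $E$. By stationarity,
\begin{equation}\label{e:diss}
E_k'(s)=-2\,\E\big[a\,(K*\sigma^k)^2(0,s)\big].
\end{equation}
In particular, $E$ is nonincreasing.

We claim that
\begin{equation}\label{e:occ}
\E\int_0^sa(0,s')\,ds'\preceq\log(2+s).
\end{equation}
Let $Q=D(0,1/4)$ and $\varphi=K*1_{D(0,3)}$. For $h\in[0,1]$ put
\[
Y^h=Y_k[B+h\varphi],\qquad I^h=\omega^{-1}\int_0^s\int_Qg_k'(Y^h).
\]
The derivative $Z=\partial_hY^h$ is nonnegative and solves $\partial_sZ=K*(g_k'(Y^h)Z)$, with $Z(\cdot,0)=1$ on $Q$. Since $Q-Q\subset\cN$, Gronwall's inequality gives $\min_QZ(\cdot,s)\ge e^{I^h}$. On the other hand,
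\[
\int_0^1Z(0,s)\,dh=Y^1(0,s)-Y^0(0,s)\le1+2s.
\]
Hence $\E e^{I^h}\le1+2s$ for some $h$. The Cameron--Martin theorem and Cauchy--Schwarz give $\E e^{I^0/2}\preceq\sqrt{1+2s}$. Jensen's inequality and stationarity yield \eqref{e:occ}.

By \eqref{e:diss}, \eqref{e:occ}, and Cauchy--Schwarz,
\[
\E\int_{s_1}^{s_2}|\partial_s\sigma^k(0,s)|\,ds\preceq\sqrt{\log(2+s_2)\,\big(E_k(s_1)-E_k(s_2)\big)}.
\]
Split $[0,e^T]$ at a fixed time $s_0$, and let first $k$, then $T$, and then $s_0$ tend to infinity. We obtain
\[
V(T):=\limsup_{k\to\infty}\E\int_0^{e^T}|\partial_s\sigma^k(0,s)|\,ds=o(\sqrt T).
\]
For any $C^1$ function $f$,
\[
\Big|f(s)-\frac1s\int_0^sf\Big|\le\frac1s\int_0^ss'|f'(s')|\,ds'.
\]
Apply this to $\sigma^k(0,\cdot)$ and integrate against $ds/s$. In the limit we get $\int_0^Td\le V(T)$.

For \eqref{e:equi} we may assume $\chi\ge0$. Put $\ell=\sqrt T$ and $\chi_\ell=\ell^{-2}\chi(\cdot/\ell)$. Then
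\[
\frac d{ds}\int\chi_\ell\,e(\sigma^k)
=-2\int\chi_\ell\,a\,(K*\sigma^k)^2+\int\partial_s\sigma^k\,\big[\chi_\ell\,K*\sigma^k-K*(\chi_\ell\sigma^k)\big].
\]
The bracket is $O(\ell^{-3})$ and is supported in a disc of radius $O(\ell)$. For fixed $s_0$ it follows that
\[
\E\Big(\int\chi_\ell\,e(\sigma_T)-\int\chi_\ell\,e(\sigma(\cdot,s_0))\Big)_+\preceq V(T)/\sqrt T\longrightarrow0.
\]
By the ergodic theorem, the second integral tends to $E(s_0)\int\chi$ in $L^1$. Since $s_0$ is arbitrary, the positive part of $\int\chi_\ell\,e(\sigma_T)-E_\infty\int\chi$ tends to zero in $L^1$. The mean of this variable also tends to zero, which proves \eqref{e:equi}.
\end{proof}

Averaging over $T\in[L,2L]$ and letting $L\to\infty$, we find a sequence of \emph{good times} $T\to\infty$ along which
\begin{equation}\label{e:good}
\sqrt T\,d(T)\to0,\qquad\int_{T-\log^2T}^Td(\tau)\,d\tau\to0.
\end{equation}

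\subsection{Small perturbations of the initial data}

For large $T$, define
\[
B'=B+T^{-3}K*1_{D(0,T^2+2)},\qquad Y'=Y[B'],\qquad\sigma'=\sign Y'.
\]
Then $Y'\ge Y$, and the laws of $B$ and $B'$ are at total variation distance $O(1/T)$. The next lemma shows that the perturbation still has a polynomial effect at logarithmic time $T$.

\begin{lem}\label{l:push}
There is an event $H_T$ with $\P[H_T^c]\preceq1/T$ on which $|B|\le T$ on $D(0,T^2+2)$ and the following holds. For every $\theta>0$,
\begin{equation}\label{e:push}
K*(\sigma'-\sigma)(x,s)\ge c_\theta T^{-10}
\quad\text{if }|x|\le T/2,\ s\le e^T,\text{ and }|K*\sigma(x,s)|\le1-\theta,
\end{equation}
where $c_\theta>0$ is deterministic. Moreover,
\begin{equation}\label{e:anti}
\P[\sigma_T(0)\ne\sign K*u_T(0)]\preceq1/T.
\end{equation}
\end{lem}

\begin{proof}
Put $R=T^2$, $h=T^{-3}$, and $r=T^{-10}$. Let $H_T$ be the event that $Y$ and $Y'$ are nonzero a.e., and that on $D(0,R+2)$ we have $|B|\le T$ and $|B(x)-B(y)|\le h/2$ whenever $|x-y|\le r$. Since $\E(B(x)-B(y))^2\preceq|x-y|$, the $1/3$-H\"older norm of $B$ on a unit disc has all moments. A union bound gives $\P[H_T^c]\preceq1/T$. We work on $H_T$, with $T$ large.

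\emph{Step 1: dilation gains area.} Let $f,f'$ take values in $\{-1,1\}$ and let $\delta\le1$. Suppose that $|K*f(y)|\le1-\theta$, and that $f'(x)\ge f(x+z)$ for all $x\in y+\cN$ and $|z|\le\delta$. Then
\begin{equation}\label{e:gain}
K*(f'-f)(y)\ge c_\theta\delta.
\end{equation}
To see this, let $F$ be the subset of $y+\cN$ where $f'\ne f$. Let $\xi(x)=(1-\rho_0(x)/\delta)_+$, where $\rho_0$ is the Euclidean distance to $\{f=1\}$. Then $|\nabla\xi|\le\delta^{-1}1_F$ a.e.\ in $y+\cN$. If $\lambda(F)\ge\theta\omega/4$, we are done. Otherwise $\xi$ takes each of the values $0$ and $1$ on a fraction at least $\theta/4$ of $y+\cN$, and Poincar\'e's inequality gives \eqref{e:gain}.

\emph{Step 2: a small bias requires a mixed past.} There is a constant $\theta_0>0$ such that if $|y|\le R+1$, $s\ge T^2$, and $|Y(y,s)|\le s/100$, then
\begin{equation}\label{e:mixed}
\lambda\{s'\le s:|K*\sigma(y,s')|\le1-\theta_0\}\ge s/4.
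\end{equation}
Let $A(s')$ be the average of $|Y(\cdot,s')|$ over $D(y,r_0)$. If the constant $r_0$ is small, then $A(s)\le s/8$ by \eqref{e:lip}. The derivative of $A$ is the average of $\sigma\,K*\sigma$, and is at least $-1$. At a time when $|K*\sigma(y,s')|>1-\theta_0$, it is at least $1-\theta_0-Cr_0-C\theta_0/r_0^2$. This is at least $1/2$ if we choose first $r_0$ and then $\theta_0$ small. So the left side $M$ of \eqref{e:mixed} satisfies $s/8\ge(s-M)/2-M$, as required.

\emph{Step 3: the perturbed solution contains a dilation.} Put $\kappa=r/R$ and
\[
\rho(x,s)=\kappa\big(R-|x|-C_0\log(1+s)\big),
\]
where $C_0\ge40$ is a constant chosen below. We claim that there is no triple $(x,s,z)$ with
\[
|z|\le\rho(x,s),\qquad Y'(x,s)\le0\le Y(x+z,s).
\]
The set of such triples is compact. If it is nonempty, choose one with $s$ minimal. Set $G(s')=K*\sigma'(x,s')-K*\sigma(x+z,s')$. Since $B'(x)-B(x+z)\ge h/2$,
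\begin{equation}\label{e:deficit}
\int_0^sG(s')\,ds'\le-h/2.
\end{equation}
By minimality and $Y'\ge Y$, we have $\sigma'(y,s')\ge\sigma(y+z',s')$ for all $y$, all $s'<s$, and $|z'|\le\rho(y,s')_+$. For $y\in x+\cN$,
\begin{equation}\label{e:radius}
\rho(y,s')\ge|z|-2\kappa+C_0\kappa\log\frac{1+s}{1+s'}.
\end{equation}
In particular, one vector $z'$ with $|z'-z|\le2\kappa$ is admissible for all these $y$. By \eqref{e:lip}, $G\ge-C\kappa$. Then \eqref{e:deficit} gives $s\ge ch/\kappa=cT^9$.

Since $Y(x,s)\le Y'(x,s)\le0$, we have $0\le Y(x+z,s)\le Crs+h\le s/100$. So Step 2 applies at $x+z$. For $s'\le7s/8$, the right side of \eqref{e:radius} is at least $|z|+C_0\kappa/20$. Hence $G\ge0$ at these times. By Steps 1 and 2, $G\ge cC_0\kappa$ on a set of such times of measure at least $s/8$. Therefore
\[
\int_0^sG\ge(cC_0-C)\kappa s/8,
\]
which contradicts \eqref{e:deficit} if $C_0$ is large. This proves the claim.

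\emph{Step 4.} For $|x|\le T$ and $s\le e^T$ we have $\rho(x,s)\ge r/2$. Thus Steps 1 and 3 give \eqref{e:push}.

If $|Y(0,e^T)|\le T$, then \eqref{e:mixed} and \eqref{e:push} give $(Y'-Y)(0,e^T)\ge cre^T>2T$. Consequently
\[
\P[|Y(0,e^T)|\le T]\le\P[Y'(0,e^T)>T]-\P[Y(0,e^T)>T]+\P[H_T^c]\preceq1/T.
\]
By \eqref{e:logtime}, the event in \eqref{e:anti} forces $|Y(0,e^T)|\le|B(0)|$. This proves \eqref{e:anti}.
\end{proof}

\subsection{Local structure at large times}

The continuum models with $p=1$ and $p=\infty$ differ by a similarity of the plane. For the rest of this section we may therefore assume $p>1$, so that $\omega>2$.

A \emph{stripe pattern} is a function with values $\pm1$ whose discontinuity set is a family of parallel lines, possibly empty, such that $x+\cN$ meets only one of the lines whenever $x$ lies on one of them. The stripe patterns form a compact subset $\cS$ of $\cU$.

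\begin{prop}\label{p:stripes}
Along the good times, $\dist(u_T,\cS)\to0$ in probability.
\end{prop}

We first prove two deterministic lemmas. Call $u\in\cU$ an \emph{equilibrium} if $u=\sign K*u$ a.e.\ on $\{K*u\ne0\}$. If $u$ takes values $\pm1$ and is locally of bounded variation, let $\mu=\frac12\|\nabla u\|$. This is length on the interface, measured in the $\ell^p$ norm. Define
\[
\cL\psi(x)=\frac12\int_{x+\cN}\psi\,d\mu.
\]
We use the sharp relative isoperimetric inequality
\begin{equation}\label{e:iso}
\mu(\cN)^2\ge\frac8\omega\min\big\{\lambda(\cN\cap\{u=1\}),\ \lambda(\cN\cap\{u=-1\})\big\}.
\end{equation}
This is a case of a theorem of Della Pietra and Gavitone \cite[Theorem 3.6]{DG}. For a bounded centrally symmetric convex domain $\Omega$, with lengths measured in a given norm, they show that the optimal constant is $8r^2/\lambda(\Omega)$, where $2r$ is the least length of a central chord. The inequality passes from smooth strictly convex norms to all norms by approximation.

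\begin{lem}\label{l:rigid}
Let $u$ be an equilibrium with values $\pm1$ and locally bounded variation. Suppose that $\int\phi\,\cL\phi\,d\mu\le\int\phi^2\,d\mu$ for all $\phi\in C_c(\R^2)$. Then $u\in\cS$.
\end{lem}

\begin{proof}
Let $\Gamma=\supp\mu$. On $\Gamma$ we have $K*u=0$, since $u$ is constant near any point where $K*u\ne0$. So \eqref{e:iso} gives $\cL1\ge1$ on $\Gamma$.

Test the hypothesis with a function $0\le\phi\le1$ that equals one on $D(x,1/4)$ and is supported in $D(x,1/3)$. This gives $\mu(D(x,1/4))\le2$ for every $x$. The hypothesis also gives
\[
\int\phi^2(\cL1-1)\,d\mu\le\frac14\iint_{x-y\in\cN}(\phi(x)-\phi(y))^2\,d\mu(x)\,d\mu(y).
\]
For $\phi(x)=\min\{1,(2-\log|x|/\log R)_+\}$, the right side is $O(1/\log R)$. Hence $\cL1=1$ $\mu$-a.e. Since $\cL1$ is lower semicontinuous,
\begin{equation}\label{e:two}
\mu(x+\cN)=2\qquad\text{for every }x\in\Gamma.
\end{equation}

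Up to sets of zero length, the reduced boundary of a bounded planar set of finite perimeter is a countable disjoint union of rectifiable Jordan curves \cite{ACMM}. Apply this to the intersection of $\{u=1\}$ with a large disc. Let $x$ lie on one of the curves, far from the boundary of the disc.

Suppose that this curve is contained in $x+\cN$, and let $l\in(0,2]$ be its $\ell^p$ length. Its coordinate projections have length at most $l/2$, so it encloses area at most $l^2/4$. Reverse the sign of $u$ inside the curve and apply \eqref{e:iso}. We get $(2-l)^2\ge4-2l^2/\omega$, that is, $l\ge4/(1+2/\omega)>2$. This is impossible.

The curve therefore contains two arcs from $x$ to the boundary of $x+\cN$, each of length at least one. By \eqref{e:two}, each has length exactly one, and there is no other interface in $x+\cN$. Such points $x$ are dense in $\Gamma$, so every point of $\Gamma$ lies on such an arc. Thus $\Gamma$ is a disjoint union of curves $\gamma:\R\to\R^2$, parametrized by $\ell^p$ length, with the following properties. We have $\|\gamma(t+1)-\gamma(t)\|=1$. The arc $\gamma((t-1,t+1))$ is the whole interface in $\gamma(t)+\cN$, and it bisects the area of that set. It remains to show that each $\gamma$ is a line.

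If $p<\infty$, strict convexity shows that $\gamma$ is straight on every unit interval, and we are done.

Let $p=\infty$. On every unit interval, some coordinate of $\gamma$ has constant derivative $1$ or $-1$. So each of the two arcs issuing from $\gamma(t)$ lies in one of the four closed triangles cut from the square by its diagonals. Since the arcs bisect the square, they lie in opposite triangles. Hence some coordinate has constant derivative $\pm1$ on all of $[t-1,t+1]$.

If both coordinates do so for some $t$, then $\gamma$ is diagonal on an interval of length two. It cannot leave the diagonal: half a unit before the point of departure, the arc would lie on one side of the diagonal and would not bisect its square. Otherwise, by connectedness of $\R$, the same coordinate works for every $t$. Then $\gamma$ is the graph of a Lipschitz function $f$ with $f(t)=\frac12\int_{t-1}^{t+1}f$. The increments $f(\cdot+a)-f$ are bounded solutions of this convolution equation, hence constant by the Choquet--Deny theorem. So $f$ is affine.
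\end{proof}

The next lemma says that every other pattern amplifies small perturbations, uniformly in a neighborhood.

\begin{lem}\label{l:unstable}
Let $u\in\cU\setminus\cS$. There exist $\ep>0$ and a nonzero function $0\le\psi\in C_c(\R^2)$, with $|K*u|<1$ on $\supp\psi$, such that the following holds. Suppose that $0<\delta\le\ep$, that $y$ is continuous, that $\tilde u\in\cU$ and $\sign y$ are within distance $\ep$ of $u$, and that $|y-K*\tilde u|\le\ep\delta$ on $D(0,1/\ep)$. Then
\begin{equation}\label{e:amplify}
K*\big[\sign(y+\delta\psi)-\sign y\big]\ge(1+\ep)\,\delta\psi.
\end{equation}
\end{lem}

\begin{proof}
We choose $\psi$ according to three cases.

(a) There is a point $x_0$ such that $u$ is not a $\pm1$-valued function of bounded variation in any neighborhood of $x_0$. Take $\psi$ supported in $D(x_0,1/4)$, with $\psi(x_0)>0$.

(b) Case (a) does not occur, and $u$ is not an equilibrium. Take any nonzero $\psi\ge0$ supported in the nonempty open set $\{|K*u|<1\}$.

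(c) Neither (a) nor (b) occurs. By Lemma \ref{l:rigid}, some $\phi\in C_c(\R^2)$ satisfies $\int\phi\,\cL\phi\,d\mu>\int\phi^2\,d\mu$. This remains true when the kernel $1_\cN$ in $\cL$ is replaced by a suitable even continuous function $0\le J\le1$ with compact support in $\cN$. The resulting operator on $L^2(\mu|_{\supp\phi})$ is compact and self-adjoint, and has a nonnegative kernel. It thus has a nonnegative eigenfunction with eigenvalue $\Lambda>1$. The eigenvalue equation extends it to a function $\psi\in C_c(\R^2)$. We have $\cL\psi(x)\ge\Lambda\psi(x')$ whenever $x'+\supp J\subset x+\cN$. Hence $\cL\psi>\psi$ on all of $\supp\psi$, including its boundary. In particular, $|K*u|<1$ there.

Suppose that the conclusion fails for $\ep=1/k$ for every $k$. Let $\delta_k,u_k,y_k$ be counterexamples, with \eqref{e:amplify} failing at $x_k$. Along a subsequence, $x_k\to x\in\supp\psi$. We have $\sign y_k\to u$ in $\cU$ and $y_k\to K*u$ locally uniformly, so $u$ is an equilibrium. This excludes (b).

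Put $F_k=\{-\delta_k\psi<y_k\le0\}$. The left side of \eqref{e:amplify} at $x_k$ equals $2\omega^{-1}\lambda(F_k\cap(x_k+\cN))$. Thus, for every $G$ with closure in $x+\cN$,
\begin{equation}\label{e:band}
\limsup_k\frac{2\lambda(F_k\cap G)}{\omega\delta_k}\le\psi(x).
\end{equation}
Suppose also that $G$ is open and that $\psi>\beta>0$ on $G$. Let $f_k$ be the function of $K*u_k$ which is $-1$ below $-(\beta-1/k)\delta_k$, is $1$ above $-\delta_k/k$, and is linear in between. On $G$, for large $k$, we have $f_k=\sign y_k$ outside $F_k$. By \eqref{e:lip},
\[
\|\nabla f_k\|\le\frac{8}{\omega(\beta-2/k)\delta_k}\,1_{F_k}\qquad\text{a.e.\ on }G.
\]
By \eqref{e:band}, the $f_k$ are bounded in $W^{1,1}(G)$, and $f_k-\sign y_k\to0$ in $L^1(G)$. Compactness shows that $u$ takes values $\pm1$ and has bounded variation in $G$. This excludes (a).

In case (c), lower semicontinuity of the total variation gives
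\[
\frac\beta2\,\mu(G)\le\liminf_k\frac{2\lambda(F_k\cap G)}{\omega\delta_k}.
\]
Sum this over finitely many disjoint sets $G$ on which $\psi$ is nearly constant, and apply \eqref{e:band} to their union. We get $\cL\psi(x)\le\psi(x)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stripes}]
By compactness, it suffices to show that each $u\notin\cS$ has a neighborhood that contains $u_T$ with probability tending to zero. Take $\psi$ and $\ep$ from Lemma \ref{l:unstable}. Decreasing $\ep$, we may assume that for some $\theta>0$ we have $|K*\tilde u|\le1-\theta$ on $\supp\psi$ whenever $\dist(\tilde u,u)\le\ep$.

Let $I=[T-\log^2T,T]$. Since $\E\dist(\sigma_\tau,u_\tau)\le d(\tau)$, it follows from \eqref{e:good} that, with probability tending to one, $H_T$ occurs and
\[
\int_I\dist(\sigma_\tau,u_\tau)\,d\tau\le\ep/3.
\]
Suppose that this happens and that $\dist(u_T,u)<\ep/3$. By \eqref{e:logtime}, $\dist(u_\tau,u)<2\ep/3$ throughout $I$. Also $\dist(\sigma_\tau,u)\le\ep$ outside a set $I_0\subset I$ of measure at most one.

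The function $v_\tau=e^{-\tau}(Y'-Y)(\cdot,e^\tau)\ge0$ satisfies
\[
\partial_\tau v_\tau=-v_\tau+K*(\sigma'_\tau-\sigma_\tau).
\]
Put $\tau_0=T-\log^2T+2$. Applying \eqref{e:push} during the first two units of $I$ gives $v_{\tau_0}\ge cT^{-10}$ on $\supp\psi$. Define
\[
\delta(\tau)=\ep\exp\big(-\ep(T-\tau)-(1+\ep)\lambda(I_0\cap[\tau_0,\tau])\big).
\]
For large $T$ we have $v_{\tau_0}>\delta(\tau_0)\psi$ on $\supp\psi$. We also have $e^{-\tau}|B|\le\ep\delta(\tau)$ on $D(0,1/\ep)$ for all $\tau\in[\tau_0,T]$.

As long as $v_\tau\ge\delta(\tau)\psi$, we claim that
\[
\partial_\tau(v_\tau-\delta\psi)\ge-(v_\tau-\delta\psi)\qquad\text{for a.e.\ }\tau.
\]
On $I_0$ this holds because $\delta'=-\delta$. Outside $I_0$ we have $\delta'=\ep\delta$, and the claim follows from \eqref{e:amplify} with $y=e^{-\tau}Y(\cdot,e^\tau)$ and $\tilde u=u_\tau$. The strict inequality on the compact set $\supp\psi$ therefore persists until time $T$, and $v_T\ge\ep e^{-1-\ep}\psi$.

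However, $e^{-T}(Y[b](x,e^T)-b(x))$ is a function of $b$ bounded by one. The total variation bound therefore gives $\E v_T(x)\preceq1/T$ for each $x$. By Markov's inequality, $\P[\dist(u_T,u)<\ep/3]\to0$.
\end{proof}

\subsection{Long-time behavior}

\begin{prop}\label{p:zero}
We have $E_\infty=0$.
\end{prop}

The proof uses a stress tensor. The derivative $\partial_iK$ is a finite odd signed measure on $\partial\cN$. For $u\in\cU$, define the bounded matrix field
\[
\Sigma_{ij}(u)(y)=\delta_{ij}\,e(u)(y)+\frac12\int\int_0^1\big[1-u(y+(1-\alpha)z)\,u(y-\alpha z)\big]\,d\alpha\;z_j\,\partial_iK(dz).
\]
Fix a smooth radial probability density $\eta$ supported in $D(0,1)$, and put $\bar\Sigma=\eta*\Sigma$. Divergences of matrix fields are taken row by row. For matrices $\Theta,\Theta'$ with rows $\Theta_i,\Theta'_k$, write
\[
[\Theta,\Theta']=\sum_{i,k}|\det(\Theta_i,\Theta_k')|.
\]

\begin{lem}\label{l:stress}
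\begin{enumerate}
\item[(i)] For $u\in\cU$, we have $|\dv\bar\Sigma(u)(x)|\preceq\int_{D(x,1)}|u-\sign K*u|$.
\item[(ii)] For $u\in\cS$ and $\eta_L=L^{-2}\eta(\cdot/L)$, we have $|\eta_L*(\tr\Sigma(u)-\frac12e(u))|\preceq1/L$.
\item[(iii)] For every $\ep>0$ there is a constant $C_\ep$ such that, for all $u\le u'$ in $\cU$,
\[
[\bar\Sigma(u)(0),\bar\Sigma(u')(0)]\le\ep+C_\ep\big(\dist(u,\cS)+\dist(u',\cS)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=K*u$, and let $\xi$ be a smooth vector field with compact support. We sum over repeated indices. Since $\partial_iK$ is odd,
\[
\int u\,\xi\cdot\nabla m=\frac12\iint u(x)u(x-z)\big(\xi_i(x)-\xi_i(x-z)\big)\,\partial_iK(dz)\,dx.
\]
Writing the increment of $\xi_i$ as an integral along the segment, we obtain
\begin{equation}\label{e:stress}
\int\Sigma_{ij}\,\partial_j\xi_i=-\int u\,\dv(m\xi)=-\int(u-\sign m)\dv(m\xi).
\end{equation}
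The last equality holds because $(\sign m)\dv(m\xi)=\dv(|m|\xi)$ a.e. This proves (i).

Let $u(y)=\sign(y\cdot\nu)$, with $|\nu|=1$. By \eqref{e:stress}, $\Sigma$ is free of divergence. It depends only on $y\cdot\nu$ and vanishes far from the interface, so $\Sigma\nu=0$. Put $I_\nu=\int K(z)|z\cdot\nu|\,dz$. The integral of $e$ across the interface is $2I_\nu$. The corresponding integral of $\tr\Sigma$ is
\[
4I_\nu+\int|z\cdot\nu|\,z\cdot\nabla K(dz)=4I_\nu-3I_\nu=I_\nu.
\]
So $\tr\Sigma-\frac12e$ has integral zero across the interface.

In a stripe pattern with normal $\nu$, almost every translate of a segment $[0,z]$ with $\|z\|\le1$ crosses at most one line. Therefore $e$ and $\Sigma$ are the sums of the contributions of the individual lines. It follows that $\Sigma\nu=0$, and that $\tr\Sigma-\frac12e$ is the derivative in direction $\nu$ of a uniformly bounded function. This proves (ii).

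Let $u\le u'$ be stripe patterns. If either is constant, its stress vanishes. Otherwise a strip on which $u=1$ is disjoint from a strip on which $u'=-1$, so the patterns have the same normal. In both cases $[\bar\Sigma(u),\bar\Sigma(u')]=0$. The map $u\mapsto\bar\Sigma(u)(0)$ is bounded. It is continuous at each point of $\cS$, since convergence to such a point takes place in $L^1_{\rm loc}$. The order on $\cU$ is closed, so compactness gives (iii).
\end{proof}

We also need the div--curl lemma of Murat and Tartar, in the following form. Suppose that uniformly bounded planar vector fields $J_k,J_k'$ converge weakly to $J,J'$, and that their divergences tend to zero in $L^1_{\rm loc}$. Then $\det(J_k,J_k')$ converges weakly to $\det(J,J')$. Here the divergences are precompact in $H^{-1}_{\rm loc}$, because they are bounded in both $L^1_{\rm loc}$ and $W^{-1,\infty}$. See \cite[Chapters 1 and 5]{Ev}.

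\begin{proof}[Proof of Proposition \ref{p:zero}]
Suppose that $E_\infty>0$, and let $T$ run through the good times. For initial data $b$, define $u_T[b]$ from $\sign Y[b]$ as before. It is increasing in $b$. Put
\[
\Theta_T[b](x)=\bar\Sigma(u_T[b])(\sqrt T\,x),\qquad
\Delta_T[b](x)=|\dv\Theta_T[b](x)|+\dist\big(u_T[b](\sqrt T\,x+\cdot),\cS\big).
\]
By Lemma \ref{l:stress}(i), \eqref{e:anti}, and \eqref{e:good},
\[
\E|\dv\Theta_T[B](x)|\preceq\sqrt T\,(d(T)+1/T)\longrightarrow0.
\]
Together with Proposition \ref{p:stripes} and stationarity, this shows that $\E\Delta_T[B](x)\to0$ uniformly in $x$.

Proposition \ref{p:stripes} and Lemma \ref{l:stress}(ii) also give, for each $L$,
\[
\limsup_T\E\big|\eta_L*\big(\tr\Sigma(u_T)-\tfrac12e(u_T)\big)(0)\big|\preceq1/L.
\]
Averages at scale $\sqrt T$ change by $o(1)$ when we convolve with $\eta$ or $\eta_L$. Moreover $\E|e(u_T)(0)-e(\sigma_T)(0)|\le2d(T)$. So \eqref{e:equi} shows that $\tr\Theta_T[B]$ converges weakly to $E_\infty/2$, in probability.

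We can therefore choose sets $\mathcal G_T$ of initial data, with $\P[B\in\mathcal G_T]\to1$, such that every sequence $b_T\in\mathcal G_T$ satisfies
\begin{equation}\label{e:typical}
\Delta_T[b_T]\to0\ \text{ in }L^1_{\rm loc},\qquad\tr\Theta_T[b_T]\to E_\infty/2\ \text{ weakly}.
\end{equation}

The fields $\Theta_T$ lie in a fixed ball of $L^\infty$, which is compact and metrizable in the weak-$*$ topology. Passing to a subsequence, assume that the law of $\Theta_T[B]$ converges to a law $\pi$. Every field in $\supp\pi$ has trace $E_\infty/2$, and so is nonzero a.e. We claim that
\begin{equation}\label{e:parallel}
[\Theta^1,\Theta^2]=0\ \text{ a.e.}\qquad\text{for all }\Theta^1,\Theta^2\in\supp\pi.
\end{equation}

Fix open neighborhoods $O_1,O_2$ of $\Theta^1,\Theta^2$. There is $c>0$ such that, for large $T$ and $i=1,2$, the set $\{b\in\mathcal G_T:\Theta_T[b]\in O_i\}$ has a compact subset $A_i$ of probability at least $c$. The set $U_i$ of functions that dominate some element of $A_i$ is closed and increasing. By \eqref{e:fkg}, $U_1\cap U_2$ has probability at least $c^2$, so it meets $\mathcal G_T$ for large $T$.

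Shrinking the neighborhoods, we obtain a subsequence and initial data $b_T^1,b_T^2,b_T\in\mathcal G_T$ such that
\[
b_T^i\le b_T,\qquad\Theta_T[b_T^i]\to\Theta^i\quad(i=1,2),\qquad\Theta_T[b_T]\to\Theta
\]
for some field $\Theta$. By Lemma \ref{l:stress}(iii) and \eqref{e:typical}, $[\Theta_T[b_T^i],\Theta_T[b_T]]\to0$ in $L^1_{\rm loc}$. The div--curl lemma gives $[\Theta^i,\Theta]=0$ a.e. By \eqref{e:typical}, $\Theta$ has a nonzero row at almost every point. All rows of $\Theta^1$ and $\Theta^2$ are parallel to that row, which proves \eqref{e:parallel}.

The law $\pi$ is invariant under translations and under $\Theta\mapsto\mathsf R\,\Theta(\mathsf R^{-1}\cdot)\,\mathsf R^{-1}$, where $\mathsf R$ is rotation by a right angle. Fix $\Theta^1\in\supp\pi$, and apply \eqref{e:parallel} to $\Theta^1$ and its translates. By Fubini's theorem, the rows of $\Theta^1$ lie a.e.\ on one fixed line through the origin. The rows of the rotated field lie on the perpendicular line. Both fields are nonzero a.e., which contradicts \eqref{e:parallel}.
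\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cont}]
Existence and uniqueness were proved in Proposition \ref{p:unique}. By \eqref{e:model},
\[
\E|Y(0,s)|=\E|B(0)|+\int_0^s(1-E(s'))\,ds'.
\]
Proposition \ref{p:zero} therefore gives
\begin{equation}\label{e:linear}
\E|Y(0,s)|/s\longrightarrow1.
\end{equation}
The fields $(Y(\cdot,s)-B)/s$ are uniformly Lipschitz and bounded by one. By \eqref{e:linear} and stationarity, each subsequential limit in law is a continuous field of modulus one, and hence is constant. Its value is uniform by symmetry.

Let $A_\pm$ be the set of $x$ such that $\pm Y(x,s)\ge0$ for all large $s$. The probabilities $\P[0\in A_+]$ and $\P[0\in A_-]$ are equal. If they are positive, the ergodic theorem gives a point $x$ with $\P[0\in A_+,\,x\in A_-]>0$. This contradicts $\P[Y(0,s)Y(x,s)>0]\to1$.
\end{proof}

\section{The discrete Schelling model}

\subsection{The early phase on the plane}

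Define $Y^w(i/w,s)=\sqrt n\,\bar X(i,s/\sqrt n)$ for $i\in\Z^2$, and interpolate bilinearly in space.

\begin{prop}\label{p:early}
As $w\to\infty$, the field $Y^w$ converges in law to $Y$, uniformly on compact subsets of $\R^2\times[0,\infty)$.
\end{prop}

\begin{proof}
By \cite[Lemma 3.2]{HS}, $Y^w(\cdot,0)$ converges in law to $B$, locally uniformly. The update rule gives
\[
Y^w(i/w,s)=Y^w(i/w,0)+\int_0^s\Big(\frac1n\sum_{j\in\fN(i)}\sign Y^w(j/w,s')-\frac{Y^w(i/w,s')}{\sqrt n}\Big)\,ds'+M_i(s).
\]
Here $M_i$ is a martingale with jumps of size at most $2/\sqrt n$, occurring at rate at most $\sqrt n$. By the exponential martingale inequality, the probability that $|M_i|$ exceeds a fixed positive number during a fixed time interval is at most $2e^{-c\sqrt n}$. A compact set contains $O(w^2)$ rescaled sites, so the martingales are uniformly negligible on it.

The integrand is bounded by two. Hence $Y^w$ is locally bounded in probability, and the term $Y^w/\sqrt n$ is negligible too. The remaining integral is uniformly Lipschitz in $(i/w,s)$ on bounded time intervals. Thus the laws are tight, and their limit points are continuous. Along an almost surely convergent coupling, take a weak-$*$ limit of the step functions $\sign Y^w(j/w,s)$. This shows that each limit point solves \eqref{e:model}, with initial data distributed as $B$. Proposition \ref{p:unique} identifies it.
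\end{proof}

\subsection{Limiting states}

Proposition \ref{p:early} concerns times $t$ of order $1/w$, when almost no clock has rung. To reach later times we use
\[
Q(t)=\E[X(0,t)\bar X(0,t)],\qquad q(t)=1-e^{-t}.
\]
We omit the time argument, and write $X_i=X(i,t)$. By translation invariance,
\begin{equation}\label{e:Q}
Q'=2\,\E\big[(\sign\bar X_0-X_0)(\bar X_0-X_0/n)\big]\ge2\big(\E|\bar X_0|-Q\big)\ge0.
\end{equation}
Only a fraction $q$ of the nodes have been updated. The next lemma uses this to show that $Q/q^2$ is almost increasing.

\begin{lem}\label{l:mono}
For large $w$ and $t\ge n^{-1/2}$,
\[
\Big(\frac Q{q^2}\Big)'\ge-C\Big(\frac1{nq^3}+\frac1{\sqrt n\,q^2}+\frac{w^{-1/4}}q\Big).
\]
\end{lem}

\begin{proof}
By \eqref{e:Q}, $(Q/q^2)'\ge2q^{-3}(q\,\E|\bar X_0|-Q)$. So it suffices to prove
\begin{equation}\label{e:Qbound}
Q\le q\,\E|\bar X_0|+C\big(n^{-1}+qn^{-1/2}+q^2w^{-1/4}\big).
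\end{equation}
Let $\rho_i$ be the indicator that clock $i$ has rung by time $t$. Put $Z_i=(1-\rho_i)X(i,0)$ and $H_i=\rho_iX_i$, so that $X=Z+H$. Bars denote averages over neighborhoods.

Given the clocks, $\bar Z_0$ has second moment at most $1/n$. Hence $\E|\bar Z_0|\le n^{-1/2}$ and $\E[\rho_0|\bar Z_0|]\le qn^{-1/2}$. Since neighborhoods are symmetric,
\[
Q=\E[Z_0\bar Z_0]+2\,\E[H_0\bar Z_0]+\E[H_0\bar H_0]\le n^{-1}+2qn^{-1/2}+\E[\rho_0|\bar H_0|].
\]
Also $q\,\E|\bar H_0|\le q\,\E|\bar X_0|+qn^{-1/2}$. It remains to bound $\E[(\rho_0-q)|\bar H_0|]$.

Let $\Lambda$ be a lattice square of side comparable to $w^{3/4}$, centered at the origin. By translation invariance,
\[
\E[(\rho_0-q)|\bar H_0|]=\frac1{|\Lambda|}\sum_{i\in\Lambda}\E[(\rho_i-q)|\bar H_i|].
\]
The symmetric difference of $\fN(i)$ and $\fN(0)$ has $O(nw^{-1/4})$ sites and does not contain $i$. By independence of the clocks, replacing $\bar H_i$ with $\bar H_0$ causes an error $O(q^2w^{-1/4})$. After this replacement, Cauchy--Schwarz bounds the sum by
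\[
\sqrt{q/|\Lambda|}\,\sqrt{q^2+q/n}\preceq q^2w^{-1/4},
\]
because $q\ge c/w$. This proves \eqref{e:Qbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $s\ge1$ and $t_1>0$, and put $t_0=s/\sqrt n$. By \eqref{e:Q} and $Q(0)\ge0$,
\[
Q(t_0)\ge2e^{-2t_0}\int_0^{t_0}\E|\bar X(0,t)|\,dt=\frac{2e^{-2t_0}}n\int_0^s\E|Y^w(0,s')|\,ds'.
\]
We have $q(t_0)^2\le s^2/n$. The error term in Lemma \ref{l:mono} has integral at most $C/s+o(1)$ over $[t_0,t_1]$ as $w\to\infty$. Proposition \ref{p:early} and Fatou's lemma therefore give
\[
\liminf_{w\to\infty}\frac{Q(t_1)}{q(t_1)^2}\ge\frac2{s^2}\int_0^s\E|Y(0,s')|\,ds'-\frac Cs.
\]
By \eqref{e:linear}, the right side tends to one as $s\to\infty$. Since $Q$ is increasing and $t_1$ is arbitrary,
\[
\E|\bar X(0,\infty)|=Q(\infty)\longrightarrow1\qquad\text{as }w\to\infty.
\]

The function $\bar X(\cdot,\infty)$ is $C/w$-Lipschitz. Cover the disc of radius $rw$ by a net of lattice points of mesh $cw$, with $c$ small and with a number of points independent of $w$. With probability tending to one, $|\bar X(\cdot,\infty)|>1/2$ at every point of the net. On this event $\bar X(\cdot,\infty)$ has constant sign on the disc. Since $X(\cdot,\infty)=\sign\bar X(\cdot,\infty)$, the theorem follows.
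\end{proof}

\subsection{Stable shapes}

We count the facets of the convex hull, a method familiar from the theory of lattice polytopes \cite{An}. The input is a theorem of B\'ar\'any, Harcos, Pach, and Tardos \cite[Theorem 3]{BHPT}: for large $r$, the points of $\Z^N$ in the Euclidean ball of radius $r$ span at least $c_Nr^{N(N-1)}$ different linear hyperplanes.

\begin{proof}[Proof of Theorem \ref{t:shape}]
The upper bound is \cite[Proposition 3.10]{HS}. For the lower bound, let $A$ be a stable shape of diameter $d$, and let $P$ be its convex hull. If $x$ is a vertex of $P$ and $z\in\fN(0)\setminus\{0\}$, then at most one of $x+z$ and $x-z$ belongs to $A$. Since $x$ agrees with the majority, exactly one does, for every such $z$. In particular, $P$ has dimension $N$ when $w\ge2$.

Let $a$ be a primitive integer vector such that $a^\perp$ is spanned by elements of $\fN(0)$. Take a vertex $x$ of the face of $P$ on which the scalar product with $a$ is largest. For every $z\in\fN(0)\cap a^\perp$, this face contains $x+z$ or $x-z$. It is therefore a facet with outer normal $a$. Its vertices are lattice points, and $\Z^N\cap a^\perp$ has covolume $|a|$. So the facet has area at least $|a|/(N-1)!$.

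By the cited theorem, there are $H\ge cw^{N(N-1)}$ such vectors $a$. The lengths of $H$ distinct nonzero integer vectors sum to at least $cH^{1+1/N}$. Thus $P$ has surface area at least $cw^{(N-1)(N+1)}$. A convex body of diameter $d$ has surface area at most $Cd^{N-1}$, so $d\ge cw^{N+1}$.
\end{proof}

\section{Open problems}

Theorem \ref{t:main} does not determine the size of a typical final region. Theorem \ref{t:shape} suggests that the correct order in the plane is $w^3$. A proof would require quantitative control of the discrete model far beyond the range of Proposition \ref{p:early}.

We expect Theorems \ref{t:main} and \ref{t:cont} to hold for $N\ge3$, but we have not proved this. Dimension two is used in the uniqueness argument, in the isoperimetric and logarithmic cutoff arguments of Lemma \ref{l:rigid}, and in the div--curl lemma. The last use appears to be the most serious. In higher dimensions, layers with different normals can be stacked along a common tangent direction without violating the balance of the averaged forces.

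With three or more opinions the dynamics is not monotone, and both the perturbation argument and positive association are lost. It would be interesting to know whether the final regions in the plane are still much wider than $w$.

\end{document}
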